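\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\id}{\mathrm{id}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-elliptic billiards with invariant circles\\ of every rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The billiard inside an ellipse has a rotational invariant circle of every
rotation number, so it has no Birkhoff instability regions. We prove that this
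property does not characterize ellipses in any class of finite smoothness. For
every $k$ we construct a strictly convex table, $C^k$-close to a circle and
$C^\infty$ except at one point, with invariant circles of all rotation numbers.
All its resonant caustics are destroyed, but each is replaced by a hyperbolic
periodic orbit with saddle connections. The proof combines a renormalization
argument with an interpolation problem for the Mellin transform of the boundary.
\end{abstract}

\section{Introduction and main result}

The billiard inside a strictly convex curve is an area-preserving twist map of a
cylinder~\cite{Birkhoff}. Transport across this cylinder is blocked by the
\emph{rotational invariant circles} (RICs), that is, by the homotopically
nontrivial invariant simple closed curves. Each RIC has a rotation number in
$(0,1)$, and the lines tangent to a convex caustic form a RIC. A RIC, or its
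caustic, is \emph{resonant} when all its points are periodic. An invariant
essential open annulus that contains no RIC is a \emph{Birkhoff instability
region}. Some trajectories cross such a region from side to side, and it carries
positive topological entropy~\cite{Angenent}.

A smooth enough table with positive curvature has RICs for a set of rotation
numbers of positive measure~\cite{Lazutkin}. Rational rotation numbers are
usually missing. Pinto-de-Carvalho and Ram\'{\i}rez-Ros~\cite{PR} showed that a
large class of entire perturbations of an ellipse destroys every resonant
elliptical caustic. A generic table has no RIC with rational rotation
number~\cite{DOP}, and in a generic analytic table the separatrices of all the
maximizing periodic orbits split transversally~\cite{BFLS}.

An ellipse has a RIC of every rotation number, and many theorems say that a table
with enough RICs of a special kind is an ellipse. This is so if the RICs foliate
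the whole cylinder~\cite{Bialy}, or a suitable part of it in a centrally
symmetric table~\cite{BM}. Two recent preprints~\cite{OpenAI} obtain the same
conclusion for smooth tables from a foliation of a neighbourhood of the
boundary, which is the classical form of the Birkhoff conjecture. Near an
ellipse, suitable infinite families of resonant caustics
suffice~\cite{ADK,KS,Koval,Huang}. So does a sequence of convex caustics whose
rotation numbers tend to $1/2$~\cite{Innami,AB}.

These results leave a basic question open. \emph{Does every non-elliptic table
have an instability region?} Equivalently, are ellipses the only tables with a
RIC of every rotation number? Gutkin's survey~\cite{Gutkin} presents a positive
answer as a consequence of the Birkhoff conjecture. However, a RIC with rational
rotation number need not be resonant, since it may be made of saddle
connections. Baranzini~\cite{Baranzini} constructed tables near the circle with
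such a RIC of rotation number $1/2$, and Kong and Wang~\cite{KW} studied the RICs
that accumulate on one unsplit separatrix of a twist map. We show that saddle
connections can occur at all the rational rotation numbers at once, so the
answer is negative.

We describe a convex table by its support function $h(\psi)$, where $\psi$ is
the angle of the outer normal. The unit circle is $h\equiv1$, and the radius of
curvature is $h+h''$.

\begin{thm}\label{thm:main}
For every integer $k\ge2$ there are billiard tables whose support function is of
class $C^k$, is arbitrarily $C^k$-close to $1$, and is $C^\infty$ except at one
point, with the following properties.
\begin{enumerate}
\item Every $\omega\in(0,1)$ is the rotation number of a RIC.
\item If $\omega$ is rational, this RIC can be chosen to consist of a hyperbolic
periodic orbit and saddle connections. No RIC is resonant.
\end{enumerate}
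In particular, these tables are not ellipses, but they have no Birkhoff
instability region and each of their trajectories has a rotation number.
\end{thm}

We start from a circle and add a small jump to a high derivative of $h$ at one
point. At every scale the jump dominates the other resonant terms. It forces a
hyperbolic periodic orbit of each rational rotation number $j$ to pass through
that point, with multipliers $e^{\pm\lambda_j}$ and $\sum\lambda_j\ll1$. Near the
point, the motion along each separatrix is almost a dilation, and dilations
commute. Hence a correction of $h$ concentrated there acts on the separatrices of
$j$ through its Mellin transform at the frequencies $2\pi l/\lambda_j$. These
frequencies are sparse, so all the splittings can be cancelled together. We also
cancel many derivatives of each splitting with respect to the energy. This keeps
the jump dominant at the resonances that accumulate on a separatrix.

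\begin{remark}
Theorem~\ref{thm:main} does not contradict the Birkhoff conjecture, because an
annulus foliated by RICs contains resonant ones. It shows that the resonant
caustics in the local rigidity theorem near the circle~\cite{ADK} cannot be
replaced by arbitrary RICs, even if all rotation numbers are required.
By~\cite{Innami}, not all our RICs come from convex caustics.
\end{remark}

\begin{remark}
The jump is essential to our method, and we do not know whether there are
$C^\infty$ or analytic examples. We make no claim about the dynamics inside the
resonant islands, and hence none about topological entropy.
\end{remark}

\begin{remark}
Three ingredients are classical: the renormalization of twist maps by commuting
pairs~\cite{MacKay}, the normal form at a saddle~\cite{Moser}, and the
exponential smallness of a splitting that is periodic on a wide complex
strip~\cite{FS}. The description of the billiard map by the support function is
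the one used in~\cite{BM}.
\end{remark}

The paper is organized as follows. Section~\ref{sec:maps} contains three lemmas
on area-preserving maps. In Section~\ref{sec:good} we introduce the tables and
describe a class of resonances that we call good. In Section~\ref{sec:close} we
choose a table in which all the good resonances have saddle connections. In
Section~\ref{sec:all} we prove that every resonance of this table is good, and we
deduce Theorem~\ref{thm:main}.

\section{Normal forms of area-preserving maps}\label{sec:maps}

We fix a large integer $s\equiv3\pmod4$, put $N=s^6$ and $K=N^2$, and then take a
much larger integer $L_0$. The letters $C,c$ denote positive absolute constants,
so $s$ may be assumed large in terms of them. The constants implied by $O(\cdot)$
may depend on $s$. A term $o(1)$ tends to zero as $L_0\to\infty$, uniformly in
all other data.

Holomorphic maps are real at real points, and charts have constant Jacobian. We
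write $X_H=(H_y,-H_x)$, and $\phi_H$ for the time-one map of $X_H$. We use Cauchy
estimates without comment. We also use the \emph{two-constants theorem}: a
holomorphic function bounded by $1$ on a polydisc with real centre, and by $\eta$
at its real points, is bounded by $\eta^c$ on the concentric polydisc of $9/10$
the size.

The first lemma is Neishtadt's theorem~\cite{Neishtadt,BG}.

\begin{lem}\label{lem:flow}
Let $U\subset\mathbb C^2$ be convex and invariant under conjugation, and let
$w\le1$. Let $F$ be holomorphic and area-preserving on the $2w$-neighbourhood of
$U$, with $|F-\id|\le\eta\le cw$. Then there is a holomorphic $H$ such that
$X_H=F-\id+O(\eta^2/w)$ and $F=\phi_H+O(e^{-cw/\eta})$ on $U$.
\end{lem}

The second one says that the map determines the vector field.

\begin{lem}\label{lem:log}
Let $B(\rho)$ be the complex ball of radius $\rho$ about $z_0$, and let
$\rho_0<\rho_1\le1$. Let $Z_1,Z_2$ be holomorphic vector fields on $B(\rho_1)$
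with $|DZ_i|\le\vartheta$ and $|Z_i(z_0)|\le\vartheta\rho_0$, where
$\vartheta=o(1)$. Suppose that, for some $0\le k\le s$, their time-one maps
differ by at most $\eta\rho^k$ on $B(\rho)$ whenever
$\rho_0\le\rho\le\rho_1/2$. Then
$Z_1-Z_2=O\big(\eta\rho_0^k+(\rho_0/\rho_1)^K\big)$ on $B(\rho_0)$.
\end{lem}

\begin{proof}
Let $m(\rho)=\sup_{B(\rho)}|Z_1-Z_2|$. In unit time, the two orbits of a point
$z\in B(\rho)$ move by $O(\vartheta\rho)$ and stay within $2m(2\rho)$ of each
other. Hence the difference of the time-one maps at $z$ is
$(Z_1-Z_2)(z)+O(\vartheta m(2\rho))$. This gives
$m(\rho)\le\eta\rho^k+2^{-K}m(2\rho)$, which we iterate.
\end{proof}

The third one is a quantitative form of Moser's normal form. We write $E=ab$ and
\begin{gather*}
\cN_\Lambda(a,b)=(e^{\Lambda(E)}a,\,e^{-\Lambda(E)}b),\qquad
D(r,\rho,k)=\{(a,b)\in\Sigma^2:|E|<r^2/4\},\\
\Sigma=\{|a|<r\}\cup\{|\arg a|<\rho,\ |a|<k\},
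\end{gather*}
where $r,\rho=o(1)$ and $1\le k\le3$. This domain consists of a \emph{core},
where $|a|,|b|<r$, and two \emph{arms}. It is star-shaped. So an area-preserving
map that is $\eta$-close to the identity on it has the form
$\id+X_P+O(\eta^2r^{-C})$, with $P=O(\eta)$, on any domain whose parameters are
smaller by $r^2$.

Let $P$ be bounded and holomorphic on $D(r,\rho,k)$. On the core we split its
power series as $P_0(E)+P_++P_-$, where $P_+$ contains the monomials $a^mb^{m'}$
with $m>m'$, and $P_-$ those with $m<m'$. As a function of $(a,E)$, the part
$P_+$ is holomorphic for $|a|<r$, and it is $O(|a|/r)\sup_{\rm core}|P|$ for
$|a|\le r/2$. The same holds for $P_-$ and $(b,E)$. Every point of the domain has
$|a|<r/2$ or $|b|<r/2$. Hence the identity $P=P_0+P_++P_-$ extends $P_\pm$ to
$\Sigma\times\{|E|<r^2/4\}$.

\begin{lem}\label{lem:moser}
Let $D=D(r,\rho,k)$, and obtain $D'$ by decreasing each parameter by at least
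$r^{3/2}$. Suppose that $\lambda=\Lambda(0)\in[r^4,1]$ and
$|\Lambda'|\le\lambda r^{-1/10}$. Let $\Psi=\id+X_P+O(\eta^2)$ be holomorphic and
area-preserving on $D$, with $|P|\le\eta\le r^{\sqrt s}$. Then there are
$\Lambda_1=\Lambda+O(\eta r^{-C})$ and an area-preserving map
$\Phi=\id+X_u+O(\eta^2r^{-C})$ on $D'$ such that
$\cN_\Lambda\Psi\Phi=\Phi\cN_{\Lambda_1}$. Here
\begin{equation}\label{eq:u}
u=\sum_{m\ge1}P_+\circ\cN_\Lambda^{-m}-\sum_{m\ge0}P_-\circ\cN_\Lambda^{m}
=O(\eta r^{-C}).
\end{equation}
\end{lem}

\begin{proof}
A point of an arm reaches the core in $O(\lambda^{-1}\log(1/r))$ steps. During
them its argument changes by $O(r^{1.8})$, so it stays in $D$. Hence the series
converge, with the stated bound, and $u\circ\cN_\Lambda-u=P-P_0$. Conjugation by
$\phi_u$ therefore turns $\cN_\Lambda\Psi$ into the normal form
$\cN_\Lambda\phi_{P_0}$, up to $O(\eta^2r^{-C})$.

We repeat this step on the core only, decreasing $r$ by $2^{-m}r^2$ at the $m$th
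repetition. The errors satisfy $\eta_{m+1}\le C^mr^{-C}\eta_m^2$, so we obtain an
exact conjugacy $\id+O(\eta^2r^{-C})$ on the core. The conjugacy equation extends
it along the arms. This takes at most $r^{-C}$ iterates, whose derivatives are at
most $r^{-C}$, so the estimate persists.
\end{proof}

\section{Resonances in billiard tables with one singular point}\label{sec:good}

Let $\cB_m$ be the $m$th Bernoulli polynomial. We recall that
$\cB_m(\xi+1)-\cB_m(\xi)=m\xi^{m-1}$. Since $s\equiv3\pmod4$, on $[0,1]$ the
polynomial $\cB_s$ is a positive multiple of $\sum_{l\ge1}l^{-s}\sin2\pi l\xi$.
Put
\[
\epsilon=L_0^{-s},\qquad r_n=L_0^{-(3/2)^n},\qquad
h_0(\psi)=1-\epsilon\cB_{s+1}(\psi/2\pi),\qquad h_{n+1}=h_n+\nu_n .
\]
The corrections $\nu_n$ will be chosen in Section~\ref{sec:close}. They will be
even, $2\pi$-periodic and holomorphic, with
\begin{equation}\label{eq:adm}
|\nu_n|\le r_n^{N/2}\quad\text{on }|\Im\psi|\le r_n^{1.4}.
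\end{equation}
The $n$th table has as support function the periodic extension of
$h_n|_{[0,2\pi]}$, but the symbol $h_n$ always denotes the analytic function
above. Each $h=h_n$ satisfies
\begin{equation}\label{eq:jump}
h(2\pi-\psi)=h(\psi),\qquad h'(0)=0,\qquad
h(\psi)-h(\psi+2\pi)=\epsilon(s+1)(\psi/2\pi)^s .
\end{equation}
It is $C^{20}$-close to $h_0$ on $|\Im\psi|\le r_n^{0.95}$, and each later table
differs from it by $O(r_n^{N/3})$ in $C^{20}$ on its own strip. For an integer
$L\ge L_0$ we put $h^L=h_n$, where $n$ is the last index with $r_n\ge1/L$. Later
tables differ from $h^L$ by $O(L^{-N/5})$.

An oriented line has a normal angle $\varphi$ and a signed distance $p$ to the
origin. We use $(\varphi,-p)$ as symplectic coordinates. The reflection with
angle of incidence $\delta$ at the point with normal angle $\psi$ is
\[
f:\big(\psi-\delta,\ h(\psi)\cos\delta-h'(\psi)\sin\delta\big)\mapsto
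\big(\psi+\delta,\ h(\psi)\cos\delta+h'(\psi)\sin\delta\big).
\]
This map is analytic where $(h+h'')\sin\delta\ne0$, and it is the true billiard
map when $0\le\psi\le2\pi$. Its generating function is $2h(\psi)\sin\delta$.
Hence the variation of $f$ caused by a variation $\nu$ of $h$ is
\begin{equation}\label{eq:var}
Df\cdot X_P,\qquad P=2\nu(\psi)\sin\delta .
\end{equation}

Let $T(\varphi,p)=(\varphi-2\pi,p)$ and $R(\varphi,p)=(-\varphi,p)$, and put
\[
f_-=TfT^{-1},\qquad S=Rf,\qquad J=f_-^{-1}f .
\]
By~\eqref{eq:jump} we have $RfR=f_-^{-1}$, so $S^2=J$. The map $S$ reverses the
area form. It fixes every point of the curve $\psi=0$, which we call the
\emph{junction}.

To each rational $j=p_j/q_j\in[0,1]$ we attach words $F_j$ and
$F_j^-=F_jJ^{-1}$. We start from $F_0=f$ and $F_1=G_0=Tf$. If $j$ is the mediant
of the Farey neighbours $i<k$, its \emph{parents}, we put $F_j=F_i^-F_k$ and
$G_j=F_k$. Induction along the Farey tree shows that $F_i^-F_k=F_kF_i$ for all
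neighbours $i<k$. So $F_j$ is a product of $q_j$ letters $f$ and $p_j$ letters
$T$. The maps $U_j=F_jS^{-1}$ are involutions, because $U_0=R$, $U_1=TR$ and
$U_j=U_kSU_i=U_iS^{-1}U_k$. We put $I_j=S^{-1}G_j$. Omitting the index, we get
\begin{equation}\label{eq:rel}
I^2=\id,\qquad IFI=F^{-1},\qquad F^-=SF^{-1}S^{-1},\qquad F^-G=GF .
\end{equation}

A word is \emph{$L$-tame} at a real point if it has at most $L$ letters, its
initial segments have derivatives bounded by $L$, and its reflections satisfy
$|\psi|\le100$ and $\sin\delta\ge1/L$. Then every segment has derivative at most
$L^2$, and every letter has $C^2$ norm at most $L^C$. By variation of constants,
a word that is $L$-tame for $h_n$ is holomorphic on a ball of radius
$L^{-C}r_n^{0.95}$, with the same bounds up to a factor $2$. In the same way, a
change of the table of size $\eta\le L^{-C}$ in $C^4$ changes the word and its
angles by $O(L^C\eta)$ in $C^1$.

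We now define the object that is renormalized. A \emph{frame of size $L\ge L_0$ at
$\omega\in(0,1/2]$} consists of Farey neighbours $i<\omega<k$ and a holomorphic
chart $(x,y)$ on
\[
\cD=\{|x|\le M,\ |y|\le1/L\},\qquad \log L_0\le M\le L .
\]
The chart has positive Jacobian, and its derivative and that of its inverse are
bounded by $L$. The words $A=F_i^-$ and $B=F_k$ of the table $h^L$ must satisfy
the following conditions in this chart.
\begin{itemize}
\item[(F1)] There are holomorphic functions $\alpha(y),\beta(y)$, bounded by $3$,
such that at $y=0$
\[
\alpha,\beta\in[1,2],\qquad \frac\alpha\beta=\frac{q_i\omega-p_i}{p_k-q_k\omega},
\qquad\alpha'\ge0\ge\beta',\qquad\alpha'\beta-\alpha\beta'=1 .
\]
\item[(F2)] There are a number $\kappa\in[L^{-s^2},L^{-\sqrt s}M^{-s}]$ and
holomorphic maps $\hat A,\hat B,\hat J$ on $\cD$. The maps $\hat A$ and $\hat B$
differ from $(x+\alpha,y)$ and $(x-\beta,y)$ by at most $L^{-\sqrt s}$, and in the
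second component by at most $\kappa M^{s^2}$. Moreover,
\[
\hat J=\id+\kappa x^{s-1}(e_1,-1+e_2),\quad |e_1|\le L^2,\quad|e_2|\le1/M,
\]
and $|\hat A\hat B-\hat B\hat A\hat J|\le L^{-s^3}$ on $\frac12\cD$.
\item[(F3)] On the real rectangle $\Pi=\{|x|\le5,\ |y|\le1/L\}$ the words $A,B,S$
are $L$-tame, and
\[
|A-\hat A|,\ |B-\hat B|\le L^{-s^3},\qquad |S-(-x,y)|\le L^{-\sqrt s}.
\]
Every reflection of $A$ and $B$ has $\partial_x\psi\ge1/L$ there. The junction
crosses $\Pi$ inside $|x|\le L^{-s^3}$.
\end{itemize}

We shall always take for $\hat J$ the map $J$ of some table. By~\eqref{eq:jump}
and~\eqref{eq:var}, $J$ is the time-one map of the nonautonomous Hamiltonian
$2\epsilon(s+1)(\psi/2\pi)^s\sin\delta$, where the angles are computed for the
convex combinations of $h$ and $h(\cdot+2\pi)$. These all have the same junction,
and their angles differ by $O(\epsilon|\psi|^{s-1}/|\sin\delta|)$. Suppose that
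\begin{equation}\label{eq:kick}
\psi=c_1x\,(1+O(M^{-2})),\qquad \sin\delta=c_2\,(1+O(M^{-2}))\qquad\text{on }2\cD,
\end{equation}
with constants $c_1,c_2>0$. Let $\kappa$ be $2s(s+1)\epsilon(c_1/2\pi)^sc_2$
divided by the Jacobian of the chart. If $\kappa$ lies in the range allowed in
(F2), then $J$ has the form required there.

\begin{lem}\label{lem:root}
There is a frame of size $L_0$ at every $\omega\in[L_0^{-1/100},1/2]$.
\end{lem}

\begin{proof}
Choose $n$ with $1-n\omega\in[\omega,2\omega)$. Take $i=0$ and $k=1/n$, so that
$A=f_-$ and $B=Tf^n$. Define the chart by $p=h_0(0)\cos d$ and
$\varphi=2\pi\omega x-d$, with $y$ a positive multiple of
$\cos\pi\omega-\cos d$. The junction is $x=0$. For the circle of radius $h_0(0)$
we have exactly $S=(-x,y)$, $A=(x+\alpha,y)$ and $B=(x-\beta,y)$, where
$\alpha=d/\pi\omega$ and $\beta=(\pi-nd)/\pi\omega$. Every reflection has
$\partial_x\psi=2\pi\omega$. We choose the multiple so that (F1) holds.

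Take $M=L_0^{1/4}$, and let $\hat A,\hat B,\hat J$ be $A,B,J$. Passing from the
circle to $h_0$ produces errors $O(\epsilon M^{s+1}\omega^{-C})$ on $2\cD$.
Also~\eqref{eq:kick} holds with $c_1=2\pi\omega$ and $c_2=\sin\pi\omega$, so
$\kappa$ lies between constant multiples of $\epsilon\omega^{s+C}$ and
$\epsilon\omega^{-C}$. Conditions (F2) and (F3) follow.
\end{proof}

We fix an absolute constant $C_0\ge4$ such that $L$-tame words of $h^L$ are
holomorphic on balls of radius $L^{1-C_0}$ in the chart of any frame. Then we fix
a much larger absolute constant $C_1$. A rational $j=p/q\in(0,1/2]$ is
\emph{$L$-good} if $q\le L^{C_1}$ and there is a frame of size $L$ at some
$\omega$ with $|q\omega-p|\le L^{-C_1}$. In this setting \emph{small} means
$O(L^{-c\sqrt s})$, and \emph{negligible} means $O(L^{-cs^3})$. Both notions
survive multiplication by $L^C$.

Let $j$ be $L$-good. Since $q_i,q_k\le L$, condition (F1) gives $i<j<k$. The pair
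of words $(A',B')$ of the parents of $j$ is obtained from $(A,B)$ by the moves
$(A,B)\mapsto(BA,B)$ and $(A,B)\mapsto(A,AB)$. By induction, as words in $A$ and
$B$,
\begin{equation}\label{eq:words}
F=A'B'=WAB,\qquad F^-=B'A'=WBA,\qquad G=B'
\end{equation}
for some word $W$. Suppose that $F$ has $m_A$ letters $A$ and $m_B$ letters $B$.
By (F1), $m_A\alpha=m_B\beta$ at some real $y_*=O(L^{2-C_1})$. We put
\[
g=\alpha(y_*)/m_B\in[1/q,\,5L/q],\qquad w=L^{-C_0},\qquad\theta=w^2 .
\]
The word $F$ is the itinerary of $0$ under the rotation of $[-\beta,\alpha)$ that
adds $\alpha$ on $x<0$ and subtracts $\beta$ on $x\ge0$, at $y=y_*$. So its
partial displacements lie in that interval. The displacement of $G$ is $-g$.

We replace $y$ by $(y-y_*)/g\theta$ and call $(x,y)$ the \emph{cell coordinates}.
By (F3) and the two-constants theorem, $F$ and $G$ differ negligibly from the same
words in $\hat A,\hat B$ on
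\[
U=\{\operatorname{dist}(x,[0,g])<w,\ |y|<1\}\subset\mathbb C^2,
\]
and even when $w$ and $1$ are multiplied by $10$. Up to small errors,
\begin{equation}\label{eq:cell}
F=(x+d(y),y),\qquad G=(x-g+d_1(y),y),\qquad I=(g-x-d_1(y),y).
\end{equation}
By (F1), $d(y)=\theta y(1+O(1/L))$, and $d_1/d$ is within $o(1)$ of a constant in
$[0,1]$. The next result says that $F$ is close to a pendulum whose saddle lies on
the junction.

\begin{pro}\label{pro:shape}
Let $j$ be $L$-good. After a negligible translation of the cell coordinates, the
origin lies on the junction and is a fixed point of $F$ with multipliers
$e^{\pm\lambda}$, where $L^{-s^2}\le\lambda\le L^{-\sqrt s/3}$. There is a
holomorphic function $H$ on $U$ with the following properties.
\begin{enumerate}
\item $F=\phi_H+O(L^{-N})$, $H\circ I=H$, $H(0)=0$, $dH(0)=0$, and
$X_H-(d(y),0)$ is small.
\item Let $y_c(x)$ be the zero of $H_y$, and let $V(x)=-H(x,y_c(x))$. Then
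\[
\theta V'(g\xi)=\lambda^2g\,\big(\cB_s(\xi)/\cB_s'(0)+o(1)\big)
\]
in $C^2$, on a complex $L^{-C}$-neighbourhood of $0\le\xi\le1$.
\end{enumerate}
\end{pro}

\begin{proof}
By~\eqref{eq:cell}, exactly one point $z$ of the junction in $U$ is mapped by $F$
to the junction. Since $FS^{-1}$ is an involution and $S$ fixes the junction,
$Fz$ has the same property. Hence $Fz=z$.

Consider a map that differs from $(x+d(y),y)$ by a small amount. Its increment
$\Delta x$ vanishes on a graph over $x$. If $v(x)$ is the increment $\Delta y$ on
this graph, then at every point
\begin{equation}\label{eq:incr}
\Delta y=v(x)+(\text{small})\,\Delta x .
\end{equation}
Let $\hat F,\hat F^-,\hat G$ be the words~\eqref{eq:words} in $\hat A,\hat B$, for
$|x|\le M/3$. Let $v$ and $v^-$ correspond to $\hat F$ and $\hat F^-$, and put
$\kappa_1=\kappa/g\theta$. By (F2), $\hat F-\hat F^-\hat J$ is negligible.
By~\eqref{eq:words}, $\hat F^-\hat G=\hat G\hat F$. Take a point $z$ on the graph
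of $\hat F$, and apply~\eqref{eq:incr} to $\hat F^-$ at $z$ and at $\hat Gz$. This
gives
\begin{align*}
v^-(x)&=v(x)+\kappa_1x^{s-1}(1+O(1/M))+\text{negligible},\\
v^-(x-g+\text{small})&=v(x)(1+\text{small}).
\end{align*}
Put $u(\xi)=v(g\xi)/(\kappa_1g^{s-1})-\cB_s(\xi)/s$ for $|\xi|\le\varrho=M/4g$.
We note that $1/\varrho=o(1)$ and $\varrho\le L^C$. The two relations and the
difference equation of $\cB_s$ yield
\[
u(\xi)-u(\xi-1+\text{small})=(\text{small})\,u(\xi)+o(1)(1+|\xi|)^s .
\]
The fixed point on the junction shows that $u(0)=o(1)$. Hence
$m(\rho)=\sup_{|\xi|\le\rho}|u'|$ satisfies
\[
m(\rho)\le o(1)\rho^s+Cm(2\rho)/\rho,\qquad 4\le\rho\le\varrho/4 .
\]
The bound on the second components in (F2) gives $u=O(\varrho^{s^2})$. We iterate
the inequality, starting from a constant $\rho$ with $C/\rho\le2^{-2s^2}$. It
follows that $u=o(1)$ on $|\xi|\le4$.

Lemma~\ref{lem:flow} provides $H$ with $F=\phi_H+O(e^{-L})$. We apply
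Lemma~\ref{lem:log} twice, with $k=0$, $\rho_1=w$ and $\rho_0=w/L$. First, it
shows that $X_H-(d(y),0)$ is small. Second, by~\eqref{eq:rel} the time-one map of
$H\circ I$ also approximates $F$, so $H\circ I-H$ has gradient $O(L^{-K})$. This
function is odd under $I$, so it is itself $O(L^{-K})$. We replace $H$ by
$(H+H\circ I)/2$. Adding a constant and an $I$-invariant function of size
$O(L^{-K/2})$, we make $H$ and $dH$ vanish at the fixed point. This proves~(1).

At $(x,y_c(x))$ we have $X_H=(0,V'(x))$, so the increment of $\phi_H$ there is
$V'(x)(O(1),1+\text{small})$. By~\eqref{eq:incr}, $V'=v(1+\text{small})$ up to a
negligible error. Finally,
$\lambda^2=(1+o(1))\theta V''(0)=(1+o(1))\kappa g^{s-3}\cB_s'(0)/s$. This
proves~(2) and the bounds on $\lambda$.

The fixed point has negligible abscissa and small ordinate. We absorb the
ordinate in $y_*$, which only changes the small errors in~\eqref{eq:cell}. The
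remaining translation is negligible.
\end{proof}

So far we have studied analytic words. We now check that they describe the true
billiard.

\begin{lem}\label{lem:true}
Let $j$ be $L$-good, and add to $h^L$ an even periodic function of $C^4$ size at
most $L^{-N/6}$. Then the saddle $z_0$ of $F$ persists and stays on the junction.
It is a true periodic trajectory with rotation number $j$. Its reflection angles
divide $[0,2\pi]$ into $q$ intervals of length at least $L^{-C}$, and each bounce
advances by $p$ intervals. Along any real curve of small slope from $z_0$ to
$Iz_0$, the $q$ reflection angles of $F$ satisfy $d\psi/dx\ge1/2L$, and each of
them sweeps a different interval.
\end{lem}

\begin{proof}
The first paragraph of the previous proof still applies, and the change of $F$ is
much smaller than $\lambda^C$. In the frame, $A$ and $B$ are $C^1$-close to shears
that fix horizontal vectors. So a vector of small slope keeps a small slope along
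$F$, and (F3) gives $d\psi/dx\ge1/2L$.

Let $\psi_0=0,\psi_1,\dots,\psi_{q-1}$ be the angles of $F$ at $z_0$, and let
$i'<k'$ be the parents of $j$. We have $F=F_{k'}F_{i'}=F_{i'}^-F_{k'}$ and
$Iz_0=G^{-1}z_0=F_{i'}z_0$. Hence the $m$th angle of $F$ at $Iz_0$ is
$\psi_{m+q_{i'}}$, with indices modulo $q$ and with $\psi_0$ replaced by $2\pi$.
Monotonicity along the segment from $z_0$ to $Iz_0$ gives
$0<\psi_{q_{i'}}<\psi_{2q_{i'}}<\dots<2\pi$, with gaps at least $g/3L$. So all the
angles lie in $[0,2\pi]$, where $f$ is the billiard map. Since
$pq_{i'}\equiv1\pmod q$, each bounce advances by $p$ places.
\end{proof}

\section{Saddle connections at the good resonances}\label{sec:close}

We call $j$ \emph{good} if it is $L$-good for some $L$. We let $L=L_j$ be the
least such integer. We fix one frame, and with it the data $H$ and
$\lambda=\lambda_j$ of Proposition~\ref{pro:shape}. The exponent of the saddle for
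a later table $h$ is $\lambda_j(h)=\lambda_j(1+o(1))$. Since $q_j\le L_j^{C_1}$,
we have $\sum\lambda_j=o(1)$.

Let $n_j$ be the last $n$ with $r_n\ge\lambda_j^{1/2}$. For $n\ge n_j$,
\begin{equation}\label{eq:sizes}
r_n^3\le\lambda_j,\qquad L_j^C\le r_n^{-1/100}.
\end{equation}
Thus the finitely many good $j$ with $n_j\le n$ are determined by
$h_0,\dots,h_n$, and we may use them to choose $\nu_n$.

We first put $H$ in normal form. Write $x=g\xi$, $y=y_c(x)+\lambda g\eta/\theta$
and $H=\lambda^2g^2\cH/\theta$. Then $\phi_H$ is the time-$\lambda$ map of $\cH$.
By Proposition~\ref{pro:shape} and because $s$ is large, $\cH$ is $C^3$-close to
the pendulum $\eta^2/2-\sin^2(\pi\xi)/2\pi^2$. After a dilation by a factor $L^C$,
it is as close as we wish to its quadratic part on the unit polydisc. So the
Morse--Darboux lemma~\cite{Vey} gives a chart $\Phi^*(a,b)$, on a polydisc of
radius $L^{-C}$, in which $H$ is a function of $ab$. Its linear part is
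$(\xi,\eta)=(a+b,a-b)$, up to $o(1)$.

We extend $\Phi^*$ by the flow of $\cH$ for times $O(\log L)$. By Gronwall's
inequality we obtain a chart on $D(L^{-C},L^{-C},3)$, with $C^{20}$ norm at most
$L^C$, that conjugates $\phi_H$ to $\cN_{\Lambda^*}$, where
$|(\Lambda^*)'|\le\lambda L^C$. Along the $a$-axis $\xi$ is close to
$\frac2\pi\arctan\frac{\pi a}2$, and likewise along the $b$-axis. So the middle of
each separatrix lies near $2/\pi$, and the arms stay in $\xi<0.9$. Near the middle
of the $a$-arm, $I$ takes the form
\[
I_\Delta:(a,E)\mapsto(\Delta(E)/a,\ E),
\]
because it preserves $H$ and reverses the flow. The same holds on the $b$-arm,
with $b$ in place of $a$ and another $\Delta$.

We want to keep this structure with increasing accuracy. Put
\[
\ell_n=\log(1/r_n),\quad k_n=1+\tfrac1{n+1},\quad
\rho_n=\min(\ell_n^{-2},\,k_nr_{n_j}),\quad D_n=D(r_n,\rho_n,k_n).
\]
The two \emph{boxes} of $D_n$ are its parts where $|\log(\pi|a|/2)|<k_n/10$ or
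$|\log(\pi|b|/2)|<k_n/10$. For $j=1/2$ we use only the $b$-box. For $n\ge n_j$ we
require the following of the table $h_n$. Identities are understood where both
sides are defined.
\begin{itemize}
\item[(H1)] There is a chart $\Phi_n$ on $D_n$, with the Jacobian of $\Phi^*$,
such that $F\Phi_n=\Phi_n\cN_{\Lambda_n}$.
\item[(H2)] On each box, $|\Phi_n^{-1}I\Phi_n-I_{\Delta_n}|\le r_n^N$ for some
$\Delta_n$.
\item[(H3)] The maps $\Phi_n,\Lambda_n,\Delta_n$, and the angles $\psi,\delta$ of
the reflections of $F$ on $D_n$ and of $I$ on the boxes, are within
$(2-k_n)\lambda^{10}$ in $C^{10}$ of their values for $\Phi^*$ and $h^L$. Each of
these $\psi$ is the centre of a disc of radius $r_n^2$ on which $h_n$ is
holomorphic and $C^{20}$-close to $1$.
\end{itemize}

In the rest of this section $r=r_n$ and $\ell=\ell_n$. We call $j$ \emph{active}
at stage $n$ if $\lambda_j\ge\ell^{-4}$. In that case $n>n_j$ and
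$\rho_n=\ell^{-2}$. On the $a$-box we use the area coordinates
$t=\log a/\Lambda(E)$ and $e=\int\Lambda\,dE$, in which $\cN_\Lambda$ is
$t\mapsto t+1$. The harmonics of a $1$-periodic function of $t$ are multiples of
$a^{z(E)}$, where $z(E)=2\pi il/\Lambda(E)$. We label them by $z=z(0)$. The
$b$-box is treated in the same way.

\begin{lem}\label{lem:high}
Suppose that $\Phi$ conjugates $F$ to $\cN_\Lambda$ and satisfies the bounds of
(H3), and that $\Phi^{-1}I\Phi=I_\Delta\Omega$ on a box, with
$\Omega-\id=O(r^{s/2})$. Then $\Omega-\id$ is $1$-periodic in $t$. After the angle
of the box is decreased by $c\rho_n/(n+2)^2$, the harmonics with $|z|>\ell^4$ add
up to $O(r^K)$. If $j$ is not active, then on a slightly smaller box
$\Phi^{-1}I\Phi=I_{\Delta'}+O(r^{K/2})$ for some $\Delta'$.
\end{lem}

\begin{proof}
Both $\Phi^{-1}I\Phi$ and $I_\Delta$ reverse $\cN_\Lambda$, so $\Omega$ commutes
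with it. We have $\rho_n\ge\min(\ell^{-2},\lambda^{1/2})$, and $|z|\ge1/\lambda$
for $z\ne0$. So $|z|>\ell^4$ implies $|z|\rho_n\ge\ell^2$. Shifting the contour
bounds these harmonics by $r^{-C}\exp(-c\ell^2/(n+2)^2)=O(r^K)$.

If $j$ is not active, only the mean $(t+c_1(e),e+c_2(e))$ of $\Omega$ remains. The
relation $I^2=\id$ gives $c_2=O(r^{K-C})$, and $c_1$ is absorbed in $\Delta$.
\end{proof}

To correct the active resonances independently, we must separate their
frequencies.

\begin{lem}\label{lem:generic}
There is a cosine polynomial $\nu'$, of degree at most $\ell$ and with
coefficients bounded by $r^N$, such that
\[
|l\,\lambda_i(h_n+\nu')-l'\lambda_j(h_n+\nu')|\ge r^{30N}
\]
for all distinct good $i,j$ with $\lambda_i,\lambda_j\ge\ell^{-20}$ and all
integers $1\le l,l'\le\ell^{50}$.
\end{lem}

\begin{proof}
For these resonances $L^C\le\ell^{1/10}$. Fix $i,j,l,l'$, and let $\Gamma$ be the
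difference above as a function of the coefficients. It is holomorphic and bounded
by $\ell^{50}$ for complex coefficients of size $r^2$. We claim that
$\sup|\Gamma|\ge r^{20N}$ on the real cube of size $r^N$.

Let $Z_i,Z_j\subset\mathbb R/2\pi\mathbb Z$ be the sets of reflection angles of
the two periodic trajectories. Each is symmetric under $\psi\mapsto-\psi$, and its
points are $L^{-C}$ apart by Lemma~\ref{lem:true}. We first show that their
Hausdorff distance is at least $r^{2N}$ somewhere in the half cube.

Suppose not. Then $q_i=q_j=q$. We label both sets in cyclic order by
$m\in\mathbb Z/q$, starting at $0$. At the centre of the cube, the angles with the
same label have derivatives that differ by $O(r^{N-C})$. Let $(y_m)$ be an odd
sequence with values in $\{0,\pm1\}$. Move the vertices of the $j$-polygon along
the tangents with velocities $y_m$. A chord that meets the table at an angle
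$\delta$ has length $2\sin\delta\,(1+o(1))$, because the curvature is $1+o(1)$. So
the bisectors turn with velocities
\begin{equation}\label{eq:bis}
\dot\psi_m=\tfrac14(y_{m-p_j}+2y_m+y_{m+p_j})+o(1).
\end{equation}
Hermite interpolation gives a cosine polynomial $\nu$ of degree at most $2q$, with
coefficients at most $r^{-o(1)}$, such that $\nu(\psi_m)=0$ and
$\partial_\psi\nu(\psi_m)=y_m-(h+h'')\dot\psi_m$. The orbit is nondegenerate, so
the motion just described is its response to the variation $\nu$.

The angles of the $i$-polygon have almost the same positions and velocities, so
its vertices have almost the same velocities. Hence~\eqref{eq:bis} also holds with
$p_i$. The $y_m$ are integers, so $y_{m-p_i}+y_{m+p_i}=y_{m-p_j}+y_{m+p_j}$. By
linearity this holds for $y_m=\sin(2\pi m/q)$, and then
$\cos2\pi i=\cos2\pi j$. This is impossible for distinct $i,j\in(0,1/2]$.

So we may assume that, somewhere in the half cube, a point of $Z_i$ is at distance
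at least $r^{2N}$ from $Z_j$. There we use the variation
\[
\nu(\psi)=\prod_{\zeta\in Z_j}\sin^4\frac{\psi-\zeta}2\,
\prod_{\zeta\in Z_i}\sin^2\frac{\psi-\zeta}2 .
\]
It moves neither trajectory and does not change $\lambda_j$. By~\eqref{eq:var},
the derivative of $\lambda_i$ is a constant of modulus $r^{o(1)}$ times
\[
\sum_m\partial_\psi^2\nu(\psi_m)\,\sin\delta_m\,\partial_a\psi_m\,\partial_b\psi_m,
\]
where $a,b$ are coordinates along the eigenvectors. The eigenvectors have small
slope, so $\partial_a\psi_m,\partial_b\psi_m\ge L^{-C}$. All the terms are
nonnegative, and one is at least $r^{8N+o(1)}$. Adding $r^{10N}\nu$ therefore
changes $\Gamma$ by at least $r^{19N}$. This proves the claim.

On the cube, $\Gamma$ is within $r^{35N}$ of its Taylor polynomial of degree $40$.
The Remez inequality~\cite{BrG} says that a polynomial of degree $k$ on a convex
body in $\mathbb R^d$ is smaller than $\eta$ times its maximum modulus on a set of
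relative measure at most $4d\eta^{1/k}$. So $|\Gamma|<r^{30N}$ on a set of
relative measure at most $r$. There are only $\ell^C$ choices of $i,j,l,l'$.
\end{proof}

Let $\mathcal Z$ be the set of labels $z$ with $0<|z|\le\ell^4$ of all the active
resonances, for the current table $h$.

\begin{lem}\label{lem:interp}
Suppose that $|\sinh(\lambda_i(h)z/2)|\ge e^{-\sqrt\ell}$ whenever $i\ne j$ are
active and $z\in\mathcal Z$ is a label of $j$. Let numbers $m_{z,k}$ be given for
$z\in\mathcal Z$ and integers $|k|\le2K$, with $m_{-z,k}=\overline{m_{z,k}}$ and
$|m_{z,k}|\le\eta\exp(-0.8|z|\ell^{-2})$. Then there is a real entire function
$\gamma$ such that
\begin{enumerate}
\item $\int_{\mathbb R}\gamma(v)e^{(k-z+\zeta)v}dv=m_{z,k}+O(\eta r^{-o(1)}|\zeta|^K)$
for $|\zeta|\le1$;
\item $|\gamma(v)|\le\eta r^{-o(1)}$ for $|\Im v|\le0.8\,\ell^{-2}$;
\item $|\gamma(v)|\le\eta\exp(-\ell^4|\Re v|/5)$ for $|\Re v|\ge10$ and
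$|\Im v|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put
\[
\Theta(\zeta)=\prod_{j\text{ active}}\ \prod_{|k|\le2K}
\sinh^K\big(\lambda_j(h)(\zeta-k)/2\big).
\]
Since $\sum\lambda_j=o(1)$, we have $|\Theta(\zeta)|\le2e^{|\Re\zeta|}$. Each point
$\zeta_0=k-z$ is a zero of order exactly $K$. There are at most $\ell^{1/5}$ active
resonances, so the leading Taylor coefficient at $\zeta_0$ has modulus at least
$\exp(-\ell^{3/4})=r^{o(1)}$. Hence there is a polynomial $\pi_{\zeta_0}$ in
$\zeta-\zeta_0$, of degree less than $K$ and with coefficients at most
$r^{-o(1)}$, such that
\[
\Theta_{\zeta_0}(\zeta)=\frac{\Theta(\zeta)\,\pi_{\zeta_0}(\zeta)}{(\zeta-\zeta_0)^K}
\,e^{(\zeta-\zeta_0)^2/\ell^4}
\]
equals $1$ to order $K$ at $\zeta_0$. It vanishes to order $K$ at the other
points. Its inverse transform
$\frac1{2\pi i}\int_{\Re\zeta=x}\Theta_{\zeta_0}(\zeta)e^{-\zeta v}d\zeta$ does not
depend on $x$. For $|x|\le\ell^4$ and $|\Im v|\le1$ it is bounded by
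\[
r^{-o(1)}\exp\Big(|x|+\frac{(x-k)^2}{\ell^4}-x\Re v+|z||\Im v|
+\frac{\ell^4}4(\Im v)^2\Big).
\]
Let $\gamma$ be the sum of these transforms with coefficients $m_{z,k}$. We take
$x=0$ to get~(2), and $x=\pm\ell^4$ to get~(3). Fourier inversion gives~(1).
\end{proof}

\begin{pro}\label{pro:newton}
The corrections $\nu_n$ can be chosen so that~\eqref{eq:adm} holds, and (H1)--(H3)
hold for every good $j$ and every $n\ge n_j$.
\end{pro}

\begin{proof}
\emph{Step 1: the start.} Let $n=n_j$. By~\eqref{eq:sizes}, all the reflection
angles on $\Phi^*(D(4r,4r,3))$ lie well inside the strip $|\Im\psi|\le r^{0.95}$.
There $h_n-h^L=O(L^{-N/5})=O(r^{2s})$. Lemma~\ref{lem:moser} gives (H1) and (H3).
Since $j$ is not active, Lemma~\ref{lem:high} gives (H2). It remains to pass from
$n$ to $n+1$. We take $\nu_n=\nu'+\nu''$.

\emph{Step 2: separating the frequencies.} Let $n_0$ be a large absolute constant.
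If $n_0$ divides $n$, we take $\nu'$ from Lemma~\ref{lem:generic}. Otherwise
$\nu'=0$. By~\eqref{eq:var} and Lemma~\ref{lem:moser}, the table $h_n+\nu'$ has
exact conjugacies $\Phi$ on slightly smaller domains, and (H2) holds for them with
error $r^{N-C}$.

The hypothesis of Lemma~\ref{lem:interp} holds for this table. Indeed, if some
resonance is active, then $\ell^4\ge L_0$. So there is a multiple $m$ of $n_0$ with
$\ell^{1/4}\le\ell_m\le\ell^{1/3}$. At stage $m$, Lemma~\ref{lem:generic} separated
all the frequencies that we need by $r_m^{30N}\gg e^{-\sqrt\ell}$. The later terms
$\nu'$ changed the exponents by $O(r_{m+n_0}^{N/2})=O(r_m^{40N})$. The terms
$\nu''$ of stages $m,\dots,n-1$ changed them by $O(r_m^K)$. This is because, by
Step~3, these terms are $O(e^{-\ell_m^4})$ near all the reflection angles of the
periodic trajectories concerned.

\emph{Step 3: the form of the correction.} Let $\gamma$ be given by
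Lemma~\ref{lem:interp} with $\eta=r^{N-C}$; the numbers $m_{z,k}$ are chosen in
Step~5. Put $\tau=r^{1.2}$, $\varsigma=2\sin(\psi/2)$ and
\[
\nu''(\psi)=\gamma\Big(\frac1{2K}\log\big((\varsigma/\tau)^{2K}+r^{K/5}\big)\Big).
\]
This function is even and $2\pi$-periodic. It is holomorphic where
$|\varsigma|<r^{1.35}$ or $|\arg(\pm\varsigma)|<1/2K$, since the argument of the
logarithm has positive real part there. On that set it is $O(e^{-\ell^4})$ unless
$e^{-11}<|\varsigma|/\tau<e^{11}$. In the latter range, and for
$|\arg\varsigma|\le0.7\ell^{-2}$, it equals $\gamma(\log(\varsigma/\tau))+O(r^{cK})$
and is $O(r^{N-C})$. This proves~\eqref{eq:adm}.

Let $n_j\le n$, and consider
$D''=D(4r_{n+1},(2\rho_{n+1}+\rho_n)/3,(k_n+k_{n+1})/2)$. Its angle is at most
$0.63\ell^{-2}$. The first reflection angle $\psi$ of $F$ vanishes at the origin,
and its two partial derivatives there lie in $[L^{-C},L^C]$. By (H3) and
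Lemma~\ref{lem:true}, for $|a|\ge|b|$ there are three cases.
\begin{itemize}
\item If $|a|\le r^{1.4}$, then $|\psi|\le r^{1.38}$.
\item If $r^{1.4}\le|a|\le r$, then $\arg\psi=\arg a+O(r^{0.1})$.
\item If $|a|\ge r$, then $|\psi|\ge r^{1.02}$ and $\arg\psi=o(1)$.
\end{itemize}
The case $|b|\ge|a|$ is the same. The other angles of $F$, and the angles of $I$ on
the boxes, are $L^{-C}$ away from $2\pi\mathbb Z$ and have much smaller imaginary
parts.

Hence $\nu''$ is holomorphic and $O(r^{N-C})$ on discs of radius $2r_{n+1}^2$ about
all these angles. Up to $O(r^K)$, it does not change $I$ on the boxes, and it acts
on $F$ only through the first reflection, on the parts of the arms where
$|\varsigma|$ is comparable to $\tau$. Lemma~\ref{lem:moser} on $D''$ gives
\[
\Phi_{n+1}=\Phi\circ(\id+X_u+O(r^{2N-C})),
\]
where $u$ is given by~\eqref{eq:u} and $P$ is a constant multiple of
$\nu''(\psi)\sin\delta$, up to $O(r^K)$. All the data change by $O(r^{N-C})$, so
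(H1) and (H3) hold at stage $n+1$. If $j$ is not active, Lemma~\ref{lem:high} gives
(H2).

\emph{Step 4: the effect on an active resonance.} Now $L^C$ and $1/\lambda$ are
$r^{-o(1)}$. Write $\Phi^{-1}I\Phi=I_\Delta\Omega$ on a box, for the table
$h_n+\nu'$. The map $\Omega$ preserves area, and $\Omega-\id$ is periodic. So
$\Omega=\id+X_Q+(0,\text{constant})+O(r^{2N-C})$, with $Q=O(r^{N-C})$ periodic in
$t$. By the relation $I^2=\id$, we may take the constant to be zero and
$Q\circ I_\Delta=Q$. The coefficients of the harmonics of $Q$ satisfy
$|Q_z(E)|\le r^{N-C}\exp(-0.8|z|\ell^{-2})$. For the new table,
\begin{equation}\label{eq:newI}
\Phi_{n+1}^{-1}I\Phi_{n+1}
=I_\Delta\circ(\id+X_{Q+u+u\circ I_\Delta})+O(r^{2N-C}).
\end{equation}
So we want $u+Q/2$ to be almost a function of $E$.

We compute $u$ at the real points of the $a$-box, where $E=O(r^3)$. On the core of
$D''$ we have $P=O(r^{2K})$, and so $P_0$ and $P_-$ are $O(r^{2K})$ on the $a$-arm.
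Hence, up to $O(r^K)$, the function $u$ is the sum of $P$ over the passage of the
orbit along that arm. The harmonics with $|z|>\ell^4$ add up to $O(r^K)$, as in
Lemma~\ref{lem:high}. The others have coefficients
\[
u_z(E)=\frac1{\Lambda(E)}\int P(a,E/a)\,a^{-z(E)}\,\frac{da}a ,
\]
where we integrate over $r^{1.25}<a<r^{1.15}$.

For this computation, rescale $a$ and $b$ by constants $1+o(1)$ and choose
$c_j=r^{o(1)}$ so that $\chi=\varsigma/c_j$ is $a+b$ plus higher-order terms. Put
$\tau_j=\tau/c_j$. We take $\chi$ as the variable of integration. This produces the
kernel
\[
\cK^+=\frac{\sin\delta}{\sin\delta(0)}\Big(\frac a\chi\Big)^{-z(E)}
\frac{\partial\log a}{\partial\log\chi}\Big|_E
=\sum_{i,m\ge0}\cK^+_{im}\,\chi^i\,(E/\chi^2)^m .
\]
It is a bounded holomorphic function of $(\chi,E/\chi^2)$ for $|\chi|\le r^{1.01}$
and $|E/\chi^2|\le\ell^{-5}$, because the change from $(a,b/a)$ to these variables
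is close to the identity. By Lemma~\ref{lem:interp}(1),
\[
u_z(E)=c_z(E)\sum_{i,m<K}\cK^+_{im}\,\tau_j^i\,(E/\tau_j^2)^m\,m_{z,i-2m}+O(r^{cK}).
\]
Here $c_z(E)$ is a constant times $\tau_j^{-z(E)}/\Lambda(E)$, and it has modulus
$r^{o(1)}$ for $|E|\le r^{2.2}$. On the $b$-box we get the same formula, with the
kernel $\cK^-$ obtained by exchanging $a$ and $b$.

On each box write $-Q_z/2c_z=\sum_md^\pm_m(E/\tau_j^2)^m$. Since
$\tau_j^2\le r^{2.2}$, we have $|d_m^\pm|\le r^{N-C}\exp(-0.8|z|\ell^{-2})$. For
$E=O(r^3)$, the terms with $m\ge K$ add up to $O(r^{cK})$. So we have to solve
\begin{equation}\label{eq:system}
\sum_{i<K}\cK^\pm_{im}\,\tau_j^i\,m_{z,i-2m}=d_m^\pm,\qquad0\le m<K .
\end{equation}

\emph{Step 5: solving the system.} We set $m_{z,k}=0$ for $k\ge2$ and for $k<2-2K$.
The $m$th pair of equations then has two new unknowns, $m_{z,-2m}$ and
$m_{z,1-2m}$. We compute their coefficients.

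Let $\mu_1(a^2-b^2)$ be the part of the quadratic terms of $\chi$ that is odd under
the exchange of $a$ and $b$. Let $\mu_2(a-b)$ be the odd part of the linear terms
of $\sin\delta/\sin\delta(0)$. The even parts contribute equally to $\cK^+_{1m}$
and $\cK^-_{1m}$, so we omit them. Put $\varrho=\sqrt{\chi^2-4E}$ and
$a_0=(\chi+\varrho)/2$. To first order $\log a=\log a_0-\mu_1\chi$, so
\[
\frac{\sin\delta}{\sin\delta(0)}\,a^{-z}\,d\log a
=a_0^{-z}\Big(\frac1\varrho+\mu_2-\mu_1+\frac{z\mu_1\chi}\varrho\Big)d\chi .
\]
The classical expansions of the powers of the Catalan series are
\[
\frac{a_0^{-z}}\varrho=\sum_m\binom{z+2m}m\frac{E^m}{\chi^{z+2m+1}},\qquad
a_0^{-z}=\sum_m\frac z{z+2m}\binom{z+2m}m\frac{E^m}{\chi^{z+2m}} .
\]
They give
\[
\cK^\pm_{0m}=\binom{z+2m}m,\qquad
\cK^+_{1m}-\cK^-_{1m}=\frac{2z}{z+2m}\binom{z+2m}m\big(\mu_2+\mu_1(z+2m-1)\big).
\]
The numbers $\mu_1,\mu_2$ are real, and $z$ is imaginary with $|z|\ge1$. So
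$|\cK^\pm_{0m}|\ge1$ and $|\cK^+_{1m}-\cK^-_{1m}|\ge|\mu_2|/(2K)^2$.

We have $2\mu_2=\cot\delta(0)\,(\partial_a\delta-\partial_b\delta)$. The second
factor has modulus $r^{o(1)}$, as does the Jacobian of $(\psi,\delta)$ with respect
to $(a,b)$. If $j\ne1/2$, then $|\cos\delta(0)|\ge C^{-q}=r^{o(1)}$. Otherwise the
periodic trajectory would follow the $2$-periodic axis of symmetry for $q$ bounces,
and its rotation number would be $1/2$.

Finally, $|\cK^\pm_{im}|\tau_j^{i-1}\le r^{-o(1)}$ for $i\ge1$. For $i\le8$ this
follows from (H3), since $\cK^\pm_{im}$ depends only on jets of order $i+1$. For
$i>8$ it follows from the Cauchy bound $r^{-1.01i-o(1)}$.

Subtracting the two equations of the $m$th pair now determines $m_{z,1-2m}$, and
either equation then determines $m_{z,-2m}$. By induction on $m$,
\[
|m_{z,k}|\le r^{-o(1)}\tau^{-1}\max|d_m^\pm|\le r^{N-C}\exp(-0.8|z|\ell^{-2}),
\]
as Lemma~\ref{lem:interp} requires. The labels $z$ and $-z$ give conjugate
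solutions. If $j=1/2$, there is one equation for each $m$, and we solve it with
$m_{z,1-2m}=0$.

With this choice $\partial_t(u+Q/2)=O(r^{cK})$ at the real points of each box. By
the two-constants theorem, the same holds near the complex boxes of $D_{n+1}$. So
the Hamiltonian in~\eqref{eq:newI} is a function of $E$ up to $O(r^{cK})$, and we
absorb it in $\Delta$. The remaining error is $r^{2N-C}\le r_{n+1}^N$. This proves
(H2).
\end{proof}

From now on the corrections are fixed, and $h_\infty=\lim h_n$.

\begin{cor}\label{cor:connection}
For every good $j$, the table $h_\infty$ has a RIC with rotation number $j$ that
consists of a hyperbolic periodic orbit and saddle connections.
\end{cor}

\begin{proof}
The curves $\Phi_n(0,b)$, $0\le b\le1$, converge in $C^1$ to an arc of the stable
manifold of the saddle $z_0$. By (H3) this arc has small slope. By (H2), $I$ maps a
piece of it near $b=2/\pi$ onto itself, reversing it. So the arc and its image
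under $I$ form an $F$-invariant curve of small slope from $z_0$ to $Iz_0$. By
Lemma~\ref{lem:true}, its $q$ successive images under the billiard map are graphs
over $q$ intervals that tile the circle. They meet at the points of the periodic
orbit, so their union is a RIC.
\end{proof}

\section{Saddle connections at all the resonances}\label{sec:all}

It remains to prove that every rational number in $(0,1/2]$ is good. We shall pass
from each convergent of its continued fraction to a later one.

Let $\omega\in(0,1/2]$, and let $j=p/q\ne\omega$ be a convergent of $\omega$. We
assume one of the following.
\begin{itemize}
\item $j$ is good and $|q\omega-p|\le L^{-C_1}$, where $L=L_j$.
\item $j=0$ and $\omega<L_0^{-1/100}$. In this case we put $L=\omega^{-1/100}$.
\end{itemize}
Let $k$ be the upper parent of $j$, with $k=1$ if $j=0$. Let $\pm$ be the sign of
$\omega-j$, and put
\[
\cT_0=\frac{p_k-q_k\omega}{|q\omega-p|}=\frac1{q|q\omega-p|}\mp\frac{q_k}q .
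\]
Since $j$ is a convergent, $\cT_0\ge1$ if $\omega>j$, and $\cT_0\ge2$ if
$\omega<j$. We look for an energy level that crosses the resonance in time $\cT_0$.

\begin{lem}\label{lem:box}
There are a table $h_m$, coordinates $(x,y)$, a real point $z_0$ of the junction
and a Hamiltonian $H$ with the properties below. If $j\ne0$, the coordinates are
the cell coordinates. Here $\sigma=|X_H(z_0)|$, and $\approx$ means equality up to
$O(\sigma^{cs^4})$.
\begin{enumerate}
\item We have $\sigma\le L^{-99}$, and $\sigma\le L^{3-C_1}$ if $j\ne0$. Also
$\cT_0\le\sigma^{-C}$, $r_m\ge\sigma^C$, and $h_n\approx h_m$ for all $n\ge m$.
\item On the complex ball of radius $\sigma^{1/2}$ about $z_0$ we have
$F\approx\phi_H$ and $D^2H=O(L^{-3})$, and $S$ is bounded in $C^2$.
\item Let $e=H$, and let $\pm t$ be the time of flight from the junction. These
coordinates are defined, with derivative bounds $\sigma^{-C}$, on a complex
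$\sigma^C$-neighbourhood of the arc $e=e_0=H(z_0)$, $-10\le t\le\cT_0/2+10$. There
$F\approx(t\pm1,e)$. Along the arc $\partial_tx\ge c\sigma$, and the slope is
$o(1)$. It is small if $j\ne0$.
\item For $|t-\cT_0/2|\le5$ we have $I\approx(\cT(e)-t,e)$, where $\cT(e_0)=\cT_0$
and $\sigma^C\le-\cT'(e_0)\le\sigma^{-C}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Near the boundary.} Let $j=0$. Let $m$ be the last index with
$r_m\ge\omega^{1/10}$, or $m=0$ if there is none. Put $x=\varphi$ and
$y=(h(\varphi)-p)/\omega^2$. For the incoming and outgoing lines,
$h(\varphi)-p$ equals $\int_0^\delta(h+h'')(\varphi+u)\sin u\,du$ and
$\int_0^\delta(h+h'')(\varphi-u)\sin u\,du$, respectively. Hence
\[
f-\id=\omega\big(\sqrt{8y}+o(1),\,o(1)\big),\qquad I=(2\pi-x,y)+O(\omega),
\]
for $x$ in a complex $\omega^{1/10}/2$-neighbourhood of $[-1,8]$ and
$|y-\pi^2/2|\le2$. Lemma~\ref{lem:flow} gives $H$, with $D^2H=O(\omega^{0.9})$.
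Lemma~\ref{lem:log} lets us assume that $H\circ I=H$, as in
Proposition~\ref{pro:shape}. The time of flight from the junction point $z$ with
ordinate $y$ to $Iz$ is holomorphic in $y$, and it equals
$(2\pi+o(1))/(\omega\sqrt{8y})$. It takes the value $\cT_0=1/\omega-1$ near
$y=\pi^2/2$. All the claims follow, with $\sigma=2\pi\omega(1+o(1))$.

\emph{Away from the separatrix.} Let $j\ne0$. We first try $h_m=h^L$, with $H$ from
Proposition~\ref{pro:shape}. Let $x_1$ be the abscissa of the second saddle $I(0)$.
The potential $V$ is positive on $(0,x_1)$ and has nondegenerate zeros at both
ends. We have
\[
H_y^2=(2+o(1))\,\theta\,(e+V),\qquad H_x=-V'+(\text{small})H_y .
\]
So the level curves with $e>0$ have small slope, and on them
$(1-o(1))\sigma\le|H_y|\le C(\sigma+\lambda x)$. The $t$-coordinate of $Iz_0$ is
\[
\cT(e)=\int_0^{x_1}\frac{dx}{|H_y|}+\cT_1 .
\]
The end correction $\cT_1$ is a time of flight between two curves $x=O(\theta y)$
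through a saddle. It is a bounded holomorphic function of the ordinate of $z_0$, on
a disc of fixed radius. By~\eqref{eq:cell} it is $\mp d_1/d+o(1)$.

At $\sigma=L^{3-C_1}$ the integral is at most $2g/\sigma=O(L^{-2}\cT_0)$, so
$\cT<\cT_0$. Let $C_2$ be a large absolute constant, and suppose that
$\cT\ge\cT_0$ at $\sigma=\lambda^{C_2}$. Then $\cT=\cT_0$ at an intermediate point,
which we take as $z_0$. There the integral is at least $1-o(1)$, so
\[
\cT'=-\int_0^{x_1}\frac{H_{yy}\,dx}{|H_y|^3}+O(1/\sigma)\le-c\theta/\sigma^2 .
\]
Since $\sigma\ge L^{-C_2s^2}$, the errors $L^{-N/5}$ are $O(\sigma^{cs^4})$. The
bounds $\sigma^{-C}$ follow from $|H_y|\ge c\sigma$.

\emph{Near the separatrix.} In the remaining case, the upper bound on $|H_y|$ gives
$\lambda\cT_0\ge c(C_2-3)\log(1/\lambda)$, so $e^{-\lambda\cT_0}\le\lambda^{100}$.
Choose $m$ with $r_m^{150}<e^{-\lambda\cT_0}\le r_m^{100}$. Then $m\ge n_j$, so
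Proposition~\ref{pro:newton} applies. In the chart $\Phi_m$, let $H$ be the
function of $E$ whose time-one map is $\cN_{\Lambda_m}$. We use the levels $E<0$
along the $a$-arm if $\omega>j$, and along the $b$-arm if $\omega<j$. For $j=1/2$
only the second case occurs.

The junction passes through the origin with slope $-1+o(1)$. So it meets such a
level where the coordinate along the arm is $a_0=(1+o(1))|E|^{1/2}$. By (H2),
claim~(4) holds with
\[
\cT=\frac{\log(\Delta_m(E)/a_0^2)}{\Lambda_m(E)}
=\frac{1+o(1)}\lambda\log\frac1{|E|},\qquad
\frac{d\cT}{d|E|}=-\frac{1+o(1)}{\lambda|E|}.
\]
Hence $\cT=\cT_0$ for some $|E|\in[r_m^{152},r_m^{98}]$. The number $\sigma$ is
comparable to $\lambda g|E|^{1/2}$, so $r_m^{80}\le\sigma\le r_m^{48}$. This
gives~(1), and it shows that the ball in~(2) lies deep inside the core.
By~\eqref{eq:sizes} and (H3), we have $D^2H(0)=O(\theta)$ and $D^3H=O(r_m^{-4})$
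there, which gives~(2).

By (H3), $X_H$ differs by $O(\lambda^{10}(|a|+|b|))$ from the corresponding field
for $\Phi^*$. On our levels that field has small slope, and its $x$-component has
modulus at least $c\lambda g(|a|+|b|)$. This gives~(3).
\end{proof}

\begin{pro}\label{pro:renorm}
There is a frame at $\omega$ of size at least $1/|q\omega-p|$.
\end{pro}

\begin{proof}
We take $x'=t$ and $y'=\mp\cT'(e_0)(e-e_0)$ as the new coordinates. They have the
right orientation, and $\cT=\cT_0\mp y'$ to first order. We take $M=L$ and the size
$L'=\lceil\sigma^{-C}\rceil$, with $C$ large. Then $L'\ge L_0$ and
$L'\ge2q\cT_0\ge1/|q\omega-p|$. We may work with $h_m$, since passing to $h^{L'}$
produces errors $O(\sigma^{cs^4})$, far below $L'^{-s^3}$.

For complex $|t|\le10L$, the flow stays within $O(L\sigma)$ of $z_0$, and $X_H$ is
constant up to a relative error $O(L^{-2})$. The junction is almost vertical in
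$(x,y)$. On this region $d\psi$ and $\sin\delta$ are also constant up to a relative
error $O(L^{-2})$. For $j\ne0$ this holds because $\sigma\le L^{3-C_1}$, while the
derivatives of $\psi$ and $\delta$ are bounded by powers of $L$ that do not depend
on $C_1$. For $j=0$ it is clear from the formulas for the chart.
So~\eqref{eq:kick} holds in the new chart, with $\sigma L^{-C}\le c_1\le\sigma L^3$
and $c_2\ge L^{-C}$. It follows that
\begin{equation}\label{eq:kappa}
\epsilon L^{-Cs}\sigma^s\le\kappa/|\cT'|\le\epsilon L^C(L^3\sigma)^s ,
\end{equation}
up to constant factors. Hence $\kappa$ is in the range required by (F2), and we
take $\hat J=J$.

Next we compare $S$ with a reflection. By~\eqref{eq:rel}, the time-one maps of $H$
and $H\circ S^{-1}$ approximate $F$ and $F^-=FJ^{-1}$. On the ball of radius $\rho$
about $z_0$, with $\sigma\le\rho\le c\sigma^{1/2}$, these maps differ by
$O(\epsilon L^C(L^3\rho)^{s-1})$. The two Hamiltonians agree at $z_0$. So
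Lemma~\ref{lem:log}, with $\rho_0=CL\sigma$, gives
\begin{equation}\label{eq:W}
H\circ S-H=O\big(\epsilon L^C(L^4\sigma)^s\big)=O(\sigma^{s/2})
\qquad\text{for }|t|\le5L .
\end{equation}
The map $S$ fixes the junction and carries the flow of $H$ to the reversed flow of
$H\circ S^{-1}$. Hence $S=(-x',y')+O(\sigma^{s/3})$. By~\eqref{eq:kappa}
and~\eqref{eq:W}, the error in the second component is at most
$\kappa L^{Cs}\ll\kappa M^{s^2}$.

Put $F^0=(x'\pm1,y')$, so that $F\approx F^0$ for $|x'|\le5L$. Suppose that
$\omega>j$. Choose $n\ge0$ with $\cT_0-n\in[1,2)$. We take the neighbours $j$ and
$(p_k+np)/(q_k+nq)$, whose words are $A=SF^{-1}S^{-1}$ and $B=GF^n=SIF^n$. We put
\[
\alpha=1,\quad\beta=\cT-n,\quad I^0=(\beta-x',y'),\quad
\hat A=S(F^0)^{-1}S^{-1},\quad\hat B=SI^0 .
\]
Then $\hat A\hat B=\hat BF^0\approx\hat B\hat AJ$.

Suppose that $\omega<j$. Let $i$ be the lower parent of $j$, and choose $n\ge0$
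with $\cT_0-n-1\in[1,2)$. We take the neighbours $(p_i+np)/(q_i+nq)$ and $j$, whose
words are $A=F^nF_i^-=F^{n+1}IS^{-1}$ and $B=F$. We put
\[
\alpha=\cT-n-1,\quad\beta=1,\quad I^0=(\alpha-x',y'),\quad
\hat A=I^0S^{-1},\quad\hat B=F^0 .
\]
Since $S^{-1}F=F^{-1}S$, we get
$\hat A\hat B\approx I^0(F^0)^{-1}S=\hat B\hat AJ$. In both cases (F1) follows from
the definition of $\cT_0$, and (F2) from the estimates on $S$.

To check (F3), use $IF=F^{-1}I$ to move the letter $I$ to the place where
$|t-\cT_0/2|\le2$. Lemma~\ref{lem:box} then gives $A\approx\hat A$ and
$B\approx\hat B$ on $\Pi$. The first half of the long orbit follows the arc of that
lemma, and the second half follows its image under $I$. So the powers of $F$
involved have derivatives at most $\sigma^{-C}$. They send $\partial_{x'}$ to almost
horizontal vectors with $x$-component at least $c\sigma$.

If $j\ne0$, the new words are products of the words of the old frame, each applied
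in the old rectangle $\Pi$, and these vectors have small slope. So the new words
are $L'$-tame, and their reflections have $\partial_{x'}\psi\ge c\sigma/L$. If
$j=0$, every reflection has $\delta=\pi\omega(1+o(1))$ and
$\partial_{x'}\psi=2\pi\omega(1+o(1))$. Finally, the junction of $h_m$ is $x'=0$.
\end{proof}

\begin{cor}\label{cor:good}
Every rational number $\omega\in(0,1/2]$ is good.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:root}, or by Proposition~\ref{pro:renorm} with $j=0$, there is a
frame at $\omega$ of some size $L\ge1/\omega$. Let $j=p/q$ be the last convergent
of $\omega$ with $q\le L^{C_1}$. Then $j\ne0$ and $|q\omega-p|\le L^{-C_1}$. So $j$
is good, and $L_j\le L$. If $j\ne\omega$, Proposition~\ref{pro:renorm} gives a frame
whose size is at least the next denominator, and we repeat the argument. After
finitely many steps we reach $j=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
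Take $s>k+1$. The periodic extension of $h_0|_{[0,2\pi]}$ is of class $C^{s-1}$.
By~\eqref{eq:adm}, $\sum\nu_n$ converges in $C^s$. So the support function of the
limit table is of class $C^k$, and it tends to $1$ in $C^k$ as $L_0\to\infty$. The
terms $\nu'$ are summable in every $C^m$ norm. The terms $\nu''$ are
$O(e^{-\ell_n^4})$ on a fixed complex neighbourhood of any $\psi\in(0,2\pi)$, for
large $n$. So the table is $C^\infty$ except at $\psi=0$.

Corollaries~\ref{cor:connection} and~\ref{cor:good} give a RIC made of a hyperbolic
orbit and saddle connections for every rational rotation number in $(0,1/2]$. Time
reversal gives those in $(1/2,1)$.

The rest follows from standard facts on twist maps~\cite{Bangert,Meiss}. The RICs in
a compact annulus are uniformly Lipschitz graphs, and their rotation number is
continuous. So limits of our RICs realize all the irrational rotation numbers.
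Orbits on a RIC minimize the action, and the minimizing periodic orbits with a given
rotation number lie on a graph. So a resonant RIC would contain our hyperbolic
orbit, which is impossible because that orbit is isolated. Disjoint RICs have
different rotation numbers, so there is no instability region. Finally, a trajectory
below a RIC rotates no faster than that RIC, and a trajectory above it rotates no
slower. Hence every trajectory has a rotation number.
\end{proof}

\end{document}
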